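\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{\mathrm{TV}\,}
\newcommand{\DT}{{\Delta t}}

\begin{document}

\title[Disappearance of vacuum and $BV$ regularization]{Instantaneous disappearance of vacuum and $BV$ regularization for self-organized systems of Euler-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional Euler-alignment system with linear pressure and any even, nonnegative kernel of bounded variation. The zero kernel, that is isothermal gas dynamics, is included. On the circle, every datum of finite energy, whatever its vacuum set, generates a global entropy weak solution which at each positive time has bounded variation and density bounded away from zero. The bounds depend on the datum only through its energy, and for a nonzero kernel the solution flocks exponentially fast. On the line, every bounded datum with compact support generates a global entropy weak solution, without concentration, whose density is immediately positive everywhere and locally of bounded variation.
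\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Hydrodynamic models of flocking describe a group that occupies part of the available space, so that vacuum is present from the start. When the model carries a pressure, vacuum has been the main obstacle to a theory of $BV$ solutions. We show here that, for the linear pressure, this obstacle exists only at the initial time. We consider
\begin{equation}\label{sys}
\begin{cases}
\partial_t\rho+\partial_x(\rho v)=0,\\[1mm]
\partial_t(\rho v)+\partial_x(\rho v^2+\rho)=\displaystyle\int_\Omega\phi(x-x')\rho(x,t)\rho(x',t)\big(v(x',t)-v(x,t)\big)\,dx',
\end{cases}
\end{equation}
where $\Omega$ is the circle $\T=\R/\Z$ or the line $\R$, and
\begin{equation}\label{ker}
\phi\ge0\ \text{ is even},\qquad \|\phi\|_{BV}:=\|\phi\|_\infty+\tv\phi<\infty .
\end{equation}
This covers the all-to-all kernel, the Cucker--Smale kernels, kernels with a sharp cut-off, and $\phi=0$. The initial data are normalized by
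\begin{equation}\label{data}
\rho_0\ge0,\qquad \int_\Omega\rho_0\,dx=1,\qquad\int_\Omega\rho_0v_0\,dx=0 .
\end{equation}
Any pressure $\alpha^2\rho$, period, mass and mean velocity reduce to this case by scaling and a Galilean transformation.

System \eqref{sys} was derived from a kinetic Cucker--Smale equation by Karper, Mellet and Trivisa \cite{KMT}. Its $BV$ theory was begun by Amadori and Christoforou \cite{AC1,AC2}, for a constant kernel on the line and $BV$ data that are uniformly positive on an interval and vanish outside it. They join the group to the vacuum by two sharp fronts, on which the momentum concentrates, and they prove in \cite{AC2} that these solutions always flock. The alternative, a rarefaction into the vacuum, has unbounded speed and infinite strength, and is left aside there. On the circle, Amadori, Chiarello and Christoforou \cite{ACC1} construct solutions for a constant kernel and $BV$ data away from vacuum. Amadori, Christoforou and Cipollone \cite{ACC2} prove exponential decay in $L^2$ for strictly positive kernels, assuming that a solution exists and that its density stays between two positive constants.

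The same restrictions appear when $\phi=0$. Nishida's theorem \cite{Nishida} and its periodic version \cite{Frid} allow large data, but require $\ln\rho_0$ and $v_0$ to be of bounded variation. Bounded data with vacuum are treated by compensated compactness in \cite{HW,LS}; see also \cite{CHW}. That method gives neither a $BV$ bound nor a lower bound on the density. The regularization from $L^\infty$ to $BV$ of Glimm and Lax \cite{GL}, see also \cite{BCM} and the recent account in \cite{CFK}, requires small oscillation around a non-vacuum state. Vacuum is known to vanish in finite time for some viscous flows \cite{LLX}.

Our first result needs no smallness, regularity, boundedness or positivity of the data. Entropy weak solutions are defined in Section~\ref{S2}.

\begin{theorem}\label{T1}
Let $\Omega=\T$, assume \eqref{ker}, \eqref{data} and
\[
\int_\T\Big(\frac12\rho_0v_0^2+\rho_0\ln\rho_0\Big)dx\le E<\infty .
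\]
Then \eqref{sys} has a global entropy weak solution with data $(\rho_0,\rho_0v_0)$ such that, for every $t>0$,
\begin{equation}\label{main}
\tv\ln\rho(\cdot,t)+\tv v(\cdot,t)+\|\ln\rho(\cdot,t)\|_\infty+\|v(\cdot,t)\|_\infty\le\exp\big(C(1+t^{-2})\big),
\end{equation}
where $C$ depends only on $E$ and $\|\phi\|_{BV}$. If $\int_\T\phi>0$, there are $C',c'>0$, depending only on $E$ and $\phi$, such that
\begin{equation}\label{flock}
\|\rho(\cdot,t)-1\|_{L^p}+\|v(\cdot,t)\|_{L^p}\le C'e^{-c't/p},\qquad t\ge1,\quad 2\le p<\infty .
\end{equation}
\end{theorem}

The second result concerns the line. It includes the data of \cite{AC1,AC2}, as well as several groups separated by vacuum.

\begin{theorem}\label{T2}
Let $\Omega=\R$, assume \eqref{ker}, \eqref{data}, and let $\rho_0$, $v_0$ be bounded and supported in $[-R_0,R_0]$. Then \eqref{sys} has a global entropy weak solution with data $(\rho_0,\rho_0v_0)$ such that, for all $R>0$ and $0<T_1<T$,
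\[
\tv\{(\ln\rho,v)(\cdot,t);[-R,R]\}+\|(\ln\rho,v)(\cdot,t)\|_{L^\infty(-R,R)}\le C,\qquad T_1\le t\le T .
\]
The constant depends only on $R$, $T_1$, $T$, $R_0$, $\|\rho_0\|_\infty$, $\|v_0\|_\infty$ and $\|\phi\|_{BV}$.
\end{theorem}

Thus the Cauchy problem of \cite{AC1,AC2} has a solution that is locally $BV$ for $t>0$ and needs no concentration term. Its support is the whole line, so it does not flock in the sense of those papers, which requires a bounded support. On the circle the vacuum is filled and flocking does take place. In particular, Theorem~\ref{T1} proves for the linear pressure and the kernels \eqref{ker} the density bounds assumed in \cite{ACC2}.

As far as we know, both theorems are new also for $\phi=0$. They have no analogue for the pressure $\rho^\gamma$, $\gamma>1$, where a bounded flow invades the vacuum at finite speed. On the line some condition at infinity is needed, since the time reversal of a centered rarefaction into vacuum creates a vacuum from positive data. We do not prove uniqueness or the case $p=\infty$ of \eqref{flock}, and we do not claim that the rate in \eqref{main} is optimal.

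The difficulty is the following. A rarefaction that meets a shock of Mach number $M$ is reflected with a relative loss of order $1/M$. Near vacuum $M$ is not bounded, so cancellation alone does not make the variation decay. We combine two estimates. First, the time integral of the pressure along \emph{every} particle path has a positive lower bound, and this forces the shocks to absorb an amount of the volume $\sqrt\rho\,dx$ proportional to their total strength. Second, they can absorb only an amount of the order of the power $2/3$ of that strength.

Several ingredients come from earlier work. The functional is Nishida's \cite{Nishida}, and the scheme is a variant of those in \cite{AG,AC1,ACC1}. Following a rarefaction until it is cancelled, and charging it to the decrease of the functional, is the idea of \cite{AC2}. The spreading of rarefactions and the weight $\sqrt\rho$ go back to \cite{GL,Lax}. Writing the alignment force as a time derivative is a standard device of the pressureless theory \cite{CCTT}, and integrating the pressure along particle paths recalls \cite{KS}.

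Section~\ref{S2} introduces the solutions and their approximations, and Section~\ref{S3} divides the proof into four steps. The central estimate is proved in Section~\ref{S4}, and the theorems in Section~\ref{S5}.

\section{Setting of the problem}\label{S2}
Let $m=\rho v$ and denote by $\mathcal G$ the right-hand side of the second equation in \eqref{sys}.

\begin{definition}
A pair $(\rho,m)\in C([0,\infty);L^1(\Omega))$ that takes the initial data is an \emph{entropy weak solution} if
\begin{itemize}
\item[(a)] $\ln\rho$ and $v$ are locally bounded in $\Omega\times(0,\infty)$, and $\int\rho v^2dx$ is bounded on bounded time intervals;
\item[(b)] \eqref{sys} holds in the sense of distributions in $\Omega\times(0,\infty)$;
\item[(c)] for every smooth entropy pair $(\mathcal U,\mathcal Q)$ on $\{\rho>0\}$ with $\mathcal U(\rho,m)$ convex, $\partial_t\mathcal U+\partial_x\mathcal Q\le\mathcal U_m\,\mathcal G$ in the same sense.
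\end{itemize}
\end{definition}

\subsection{Lagrangian coordinates}
All approximations live on a circle $\R/\ell\Z$, $\ell\ge1$, with a kernel satisfying \eqref{ker} there. Let $y\in\T$ be the mass coordinate, $u=1/\rho$, and $X(y,t)$ the position of the particle $y$. Thus $X_y=u$, $X_t=v$ and $X(y+1,t)=X(y,t)+\ell$, and we choose $X(0,0)=-\ell/2$. For bounded solutions away from vacuum, \eqref{sys} and its entropy inequalities are equivalent \cite{Wagner} to
\begin{equation}\label{lag}
u_t-v_y=0,\qquad v_t+\rho_y=F:=b-av
\end{equation}
and the corresponding inequalities. Here, with a prime denoting evaluation at $y'$,
\[
a=\int_0^1\phi(X-X')\,dy',\qquad b=\int_0^1\phi(X-X')v'\,dy' .
\]
From \eqref{ker} we get $\int F\,dy=0$, $\int vF\,dy\le0$, and
\begin{equation}\label{ab}
a\ge0,\qquad \|a\|_\infty+\tv a\le\|\phi\|_{BV},\qquad\|b\|_\infty+\tv b\le\|\phi\|_{BV}\|v\|_{L^1}.
\end{equation}
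Moreover,
\begin{equation}\label{Z}
F=-Z_t,\qquad Z:=\int_0^1\Phi(X-X')\,dy',\qquad\Phi(x):=\int_0^x\phi .
\end{equation}

\subsection{Waves and interactions}
The characteristic speeds of \eqref{lag} are $\mp\rho$. We set
\[
\theta=\sqrt\rho,\qquad w=\ln\rho+v,\qquad z=\ln\rho-v,
\]
and write $[f]=f_r-f_l$ for a jump. Across an $i$-wave of size $\eps$,
\begin{equation}\label{waves}
[\ln\rho]=(-1)^i2\eps,\qquad[v]=2g(\eps),\qquad g(\eps)=\begin{cases}\eps&\eps\ge0\ \text{(rarefaction)},\\ \sinh\eps&\eps<0\ \text{(shock)}.\end{cases}
\end{equation}
A shock has speed $(-1)^i\theta_l\theta_r$. We call $\sigma=|\eps|$ its strength and
\[
N(\sigma)=\sigma+\sinh\sigma
\]
its \emph{content}. By \eqref{waves}, the jump of $w$ is
\begin{equation}\label{wjump}
\begin{array}{ll}
4\eps\ \text{ at a 2-rarefaction},\quad&-2N(\sigma)\ \text{ at a 2-shock},\\
0\ \text{ at a 1-rarefaction},&-2(\sinh\sigma-\sigma)\ \text{ at a 1-shock}.
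\end{array}
\end{equation}
The symmetry $(y,v)\mapsto(-y,-v)$ exchanges the two families, and $w$ with $z$. Every Riemann problem is uniquely solved by
\begin{equation}\label{RP}
\eps_2-\eps_1=\tfrac12[\ln\rho],\qquad g(\eps_1)+g(\eps_2)=\tfrac12[v],
\end{equation}
and by \eqref{wjump} its solution does not increase the maximum of $w$ or of $z$.

\begin{lemma}\label{int}
\begin{itemize}
\item[(a)] Waves of different families cross with unchanged sizes.
\item[(b)] Two shocks of one family merge into a shock whose content is the sum of their contents, and reflect a rarefaction.
\item[(c)] A shock of strength $\sigma$ and a rarefaction of size $\beta$ of one family reflect a shock. They transmit a shock of strength $\sigma'\in(\sigma-\beta,\sigma)$, or else, only if $\sigma\le\beta$, a rarefaction of size in $[0,\beta)$. The total content drops by some $d>0$. The content of the reflected shock and the amount of rarefaction destroyed are each at most $d\cosh\sigma$.
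\item[(d)] If the jump of $v$ across a wave is multiplied by $1-s$, $0<s<1$, the wave keeps its family and type and becomes weaker. A shock reflects a rarefaction. A rarefaction of size $\eps$ loses at most $s\eps$ and reflects a shock of content $s\eps$. A jump in $v$ alone produces a content of at most $|[v]|$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{RP}. For waves $\eps',\eps''$ of one family, the transmitted size $\gamma$ and the reflected size $r$ satisfy
\[
\gamma-r=\eps'+\eps'',\qquad g(\gamma)+g(r)=g(\eps')+g(\eps'').
\]
Since $g$ is increasing, comparison with $r=0$ gives $r>0$ in case (b) and $r<0$ in case (c). In case (b), adding the two identities proves the claim.

In case (c) with $\gamma=-\sigma'<0$ they read $\sigma'=\sigma-\beta+|r|$ and $\sinh\sigma-\sinh\sigma'=\beta+\sinh|r|$. Hence $d=2(\sigma-\sigma')>0$ and $\beta+\sinh|r|\le\frac d2\cosh\sigma$. If $\gamma\ge0$ they give $\beta-\gamma=\sigma+|r|$ and $N(|r|)=\sinh\sigma-\sigma$. Hence $d=2\sigma$ and $\beta-\gamma+\sinh|r|=\sinh\sigma\le\frac d2\cosh\sigma$. As $N(|r|)\le2\sinh|r|$, (c) follows.

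In (d) the equation is $g(r)+g(\eps+r)=(1-s)g(\eps)$. So $r$ lies between $0$ and $-\eps$, and $N(|r|)=s\eps$ if $\eps>0$. A jump in $v$ alone gives $\eps_1=\eps_2$ and $g(\eps_1)=[v]/4$.
\end{proof}

\subsection{Approximate solutions}
Fix a piecewise constant datum with $u_0>0$, $\int u_0\,dy=\ell$ and $\int v_0\,dy=0$. For $\nu\in\mathbb N$ put $\eta=\DT=1/\nu$. The $\nu$-approximate solution is piecewise constant and obeys the following rules.
\begin{enumerate}
\item Riemann problems are solved by \eqref{RP}. A rarefaction larger than $\eta$ is split into fronts of size at most $\eta$.
\item A shock has its exact speed. A 2-rarefaction front has speed $\rho_l$, and a 1-rarefaction front has speed $-\rho_r$. As usual \cite{Bressan}, we alter the speeds so that fronts meet only in pairs and never at the times $t^n=n\DT$. The change is at most $\eta|[\rho]|$, and it keeps the speed between the characteristic speeds of the two sides, strictly so for a shock.
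\item $X$ is defined by $X_y=\ell u/\int_0^1u\,dy$, with $\int_0^1X\,dy$ constant in time.
\item At each time step $t^n$, $v$ is replaced by $v+\DT\,\tilde F$, where $\tilde F=\tilde b-\tilde av$. The step functions $\tilde a,\tilde b$ are obtained by sampling $a,b$ on a partition of mesh at most $\DT$ whose nodes avoid the fronts.
\end{enumerate}
Two rarefaction fronts of the same family never meet. By Lemma~\ref{int}, a rarefaction front never grows. We omit the index $\nu$ and define the \emph{linear functional}
\[
L(t;I)=\sum_{\text{shocks in }I}N(\sigma),\qquad L(t)=L(t;\T).
\]
By periodicity $\sum g(\eps)=0$. Hence $L(t)=\sum|\eps|$ over all fronts, which is the form used in \cite{AC2}, and $\tv v\le4L$. On any interval, $\tv\ln\rho\le\tv v$.

The symbols $O(\cdot)$ and $o(1)$ refer to $\nu\to\infty$ on a bounded time interval and \emph{may depend on the fixed datum}. Constants called $C$ depend on it only as indicated. We write $e=\frac12v^2+\ln\rho$.

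\begin{lemma}\label{scheme}
Let $T>0$. For large $\nu$ the scheme is defined on $[0,T]$ and has finitely many fronts. Moreover:
\begin{itemize}
\item[(i)] $L$, $\ln\rho$, $v$ and the total size of all rarefactions ever created are $O(1)$.
\item[(ii)] The total size of the fronts crossing a line $y=\mathrm{const}$ is $O(1)$, uniformly in $y$.
\item[(iii)] Each front satisfies the jump conditions and the entropy inequalities up to $O(\eta|\eps|)$. Uniformly, $\tilde F=F+O(\DT)$, $X_t=v+o(1)$ and $Z_t=-F+o(1)$. Also $\int u=\ell+o(1)$ and $\int v=o(1)$, and a time step raises $\int e$ by at most $O(\DT^2)$.
\item[(iv)] A subsequence converges in $C([0,T];L^1)$ to an entropy solution of \eqref{lag}, whose energy $\int e\,dy$ does not exceed its initial value.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose provisionally that $\ell/2\le\int u\le2\ell$ and $|\int v|\le1$. Interactions do not increase $L$. By \eqref{ab} and Lemma~\ref{int}(d), a time step raises it by $O(\DT)(1+L)$. So $L$, $\ln\rho$ and $v$ are $O(1)$, and $a,b$ are Lipschitz in $y$. Statement (iii) now follows from rules (2)--(4), and it shows that the provisional bounds persist for large $\nu$. The sum of all the drops $d$ is $O(1)$. Therefore so is the amount of rarefaction destroyed, and hence also the amount created. This gives (i).

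In particular, only finitely many interactions split a rarefaction. Suppose that interactions accumulate at a first time $t_*$. Shortly before $t_*$ the number of fronts is constant, so each interaction emits exactly one 1-front and one 2-front. Label the fronts from left to right. Their positions are Lipschitz and have limits at $t_*$. Among the fronts with a common limit that interact infinitely often, the leftmost is eventually a 1-front and the rightmost a 2-front. These two move apart, which is a contradiction.

For (ii), sum $|\eps_j|\{y_j-y\}$ over the 2-fronts, where $y_j$ are their positions and $\{\cdot\}$ is the fractional part. By (i) and Lemma~\ref{int}, transport, interactions and time steps change this sum by $O(1)$ in total. It drops by $|\eps_j|$ at each crossing. The 1-fronts are symmetric. Finally, (iv) follows from (i), (iii) and Helly's theorem.
\end{proof}

\section{Outline of the proof}\label{S3}
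We divide the proof into four steps.

\medskip
$\bullet$ Step 1: Approximation of the data.

Take $\ell=1$ for Theorem~\ref{T1}. For Theorem~\ref{T2} take $\ell=n$, and extend periodically the restriction of $\phi$ to $[-n/2,n/2]$. Let $(\bar\rho^n,\bar m^n)$ be the averages of $(\rho_0,\rho_0v_0)$ on cells of length $1/n$, and put
\begin{equation}\label{approx}
(\rho_0^n,m_0^n)=(1-n^{-2})(\bar\rho^n,\bar m^n)+n^{-2}(1/\ell,0).
\end{equation}
These data are piecewise constant, have positive density, satisfy \eqref{data}, and converge in $L^1$. By convexity their energy is at most that of the original datum, up to a term that vanishes with $1/n$; for $\ell=1$ it is at most $E$. Lemma~\ref{scheme} provides a global solution $(\rho^n,v^n)$. We need bounds that are independent of $n$.

\medskip
$\bullet$ Step 2: An upper bound on the Riemann invariants.

On the line such a bound is inherited from the data. On the circle it is created by the flow.

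\begin{lemma}\label{upper}
Let $\ell=1$ and $\int e(y,0)\,dy\le E$. There is $C=C(E,\|\phi\|_{BV})$ such that, on every bounded time interval and for large $\nu$,
\[
|v|+\ln\rho\le C/\min\{t,1\}.
\]
\end{lemma}

\medskip
$\bullet$ Step 3: A local bound on the linear functional.

This is the central estimate. It involves neither the initial variation nor a lower bound on the density.

\begin{proposition}\label{key}
Let $K,B\ge1$ and $0<h\le\min\{1,T\}$. Let either $I=I_0=\T$, or $I\subset I_0\subset[0,1]$ be intervals such that $|I|\ge1/2$ and $I_0$ contains the $10e^Kh$-neighborhood of $I$. Assume that, for large $\nu$ and $T-h\le t\le T$,
\begin{equation}\label{H}
|v|+\ln\rho\le K\ \text{ and }\ |X|\le B\ \text{ on }I_0,\qquad\|v\|_{L^2(0,1)}+\|X\|_{L^2(0,1)}\le B .
\end{equation}
If $I_0=\T$, the bound on $X$ is meant on $[0,1]$. Then
\[
\limsup_{\nu\to\infty}L(T;I)\le\exp\big(C(K+h^{-2})\big),\qquad C=C(B,\|\phi\|_{BV}).
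\]
\end{proposition}

\medskip
$\bullet$ Step 4: The tails and the limit $n\to\infty$.

On the line, Proposition~\ref{key} applies away from the extreme particles. The next lemma says that these particles leave every bounded set at once.

\begin{lemma}\label{tail}
In the setting of Theorem~\ref{T2}, let $R>0$, $0<t\le T$ and $\delta=\exp(-C(1+R)^2/t^2)$, where $C$ is large and depends only on $T$, $R_0$, $\|\rho_0\|_\infty$, $\|v_0\|_\infty$ and $\|\phi\|_{BV}$. For $n\ge1/\delta$, the solution $(\rho^n,v^n)$ satisfies $X(\delta,t)<-R$ and $X(1-\delta,t)>R$.
\end{lemma}

Helly's theorem then gives the solution, as shown in Section~\ref{S5}.

\section{Local decay of the linear functional}\label{S4}
In this section we prove Proposition~\ref{key}. Constants $C$ depend only on $B$ and $\|\phi\|_{BV}$. We first work on a single time window $[t_0,t_0+h]$, $h\le1$, on which \eqref{H} holds. Put $c=2e^K$, let $I_j$ for $j\geq 1$ be the $jch$-neighborhood of $I$, and assume $I_5\subset I_0$. Fronts and characteristics in $I_0$ have speed less than $c$.

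\subsection{Local bounds}
For a Lipschitz function $f\ge0$ on $\T$, set
\[
L_f=\sum_{\text{shocks}}N(\sigma_j)f(y_j),\qquad\|f\|=\|f\|_\infty+\|f'\|_{L^2}.
\]
The function $v$ decreases only at shocks, and by $2\sinh\sigma$. Hence $\int f|dv|\le4L_f+\int f\,dv=4L_f-\int f'v\,dy$, and
\begin{equation}\label{Lf}
\int f\,|dv|+\max f|v|\le C(L_f+\|f\|).
\end{equation}
By \eqref{ab} and Lemma~\ref{int}(d), the content created and the rarefaction destroyed at a time step, both weighted by $f$, are therefore at most
\begin{equation}\label{step}
C\DT\,(L_f+\|f\|).
\end{equation}

For $j=0,3$ consider the cut-off functions
\[
\zeta_j(y,t)=\min\Big\{1,\Big(j+2-\frac{t-t_0}h-\frac{\operatorname{dist}(y,I)}{ch}\Big)^+\Big\}.
\]
They do not increase along fronts, vanish outside $I_{j+2}$ and satisfy $\|\zeta_j\|\le C/h$. Moreover $\zeta_0=1$ on $I$ and $\zeta_3=1$ on $I_3$. Apply \eqref{Lf}, \eqref{step} and Gronwall's lemma with $f=\zeta_3$, and set
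\begin{equation}\label{Lstar}
L_*=C\Big(\frac1h+\limsup_{\nu\to\infty}L(t_0;I_5)\Big)\ge2 .
\end{equation}
For a suitable $C$ and large $\nu$, the following hold in $I_3$ throughout the window:
\begin{itemize}
\item[(L1)] $L(t;I_3)\le L_*$ and $|\tilde F|\le L_*$;
\item[(L2)] each time step creates a content, and destroys an amount of rarefaction, of at most $L_*\DT$;
\item[(L3)] the sum of the drops $d$ of Lemma~\ref{int}(c) is at most $L_*$.
\end{itemize}

\subsection{The volume absorbed by the shocks}
Consider the trapezoid
\[
\mathcal T=\{(y,t):\ t_0\le t\le t_0+h,\ \operatorname{dist}(y,I)\le2ch+c(t_0+h-t)\}.
\]
Its sections lie between $I_2$ and $I_3$. No front or characteristic enters it through the lateral sides. Define
\[
A(t)=\sum_{\text{shocks in }\mathcal T\text{ at time }t}|[\theta]| .
\]

To interpret $A$, call $dy/\theta$ the \emph{volume}, and transport it along the 2-characteristics $\dot y=\rho$. Its flux through a curve of speed $\dot y$ is $\theta-\dot y/\theta$. The jump of this flux across a front is
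\[
[\theta]\Big(1+\frac{\dot y}{\theta_l\theta_r}\Big),
\]
which is $O(\eta|\eps|)$ for a 1-front. The volume is thus conserved across 1-fronts, up to a total error $O(\eta)$, and it is unaffected by time steps. At a 2-front, rule (2) gives the following.
\begin{itemize}
\item A 2-shock absorbs volume from its right at the rate $|[\theta]|+O(\eta|\eps|)$, and emits none.
\item A 2-rarefaction absorbs none. It emits volume to its right at a rate of at most $2[\theta]\le2e^{K/2}\eps$, and to its left at the rate $O(\eta\eps)$.
\end{itemize}
In particular, 2-characteristics never cross 2-fronts. We ignore the finitely many characteristics through points where fronts meet or are created.

\begin{lemma}\label{vol}
One has $\displaystyle\int_{t_0}^{t_0+h}A(t)\,dt\le Ce^KL_*^{2/3}+o(1)$.
\end{lemma}

\begin{proof}
Let $J=[t_1,t_1+\tau]$ be a subinterval of the window. Let $D$ be the sum of the drops $d$ in $I_3$ during $J$, and put
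\[
\lambda=K+2L_*\tau+4\ln L_*,\qquad Q=\lambda D+\tau L_* .
\]
We claim that
\begin{equation}\label{sub}
\int_JA\,dt\le C+Ce^{K/2}\tau Q+o(1).
\end{equation}
The lemma follows by dividing the window into $\lceil L_*^{2/3}\rceil$ equal parts. Indeed, then $\tau\le L_*^{-2/3}$ and $\lambda\le K+CL_*^{1/3}$, while the numbers $D$ add up to at most $L_*$ by (L3).

By symmetry it suffices to prove \eqref{sub} for the 2-shocks. Define the \emph{level}
\[
\omega=w-L_*\DT\cdot\#\{n:\ t_1<t^n\le t\},
\]
so that $\omega\le w\le\omega+2L_*\tau$ for large $\nu$. By \eqref{wjump} and (L1), the level does not increase along a 2-characteristic. A 2-shock is \emph{low} if $\omega_r<-\lambda$, and \emph{high} otherwise.

When a 2-front takes part in an interaction or a time step, we call the outgoing 2-front at that point, if any, its \emph{successor}. A 2-front is \emph{old} if it descends through successors from a front present at time $t_1$. Otherwise it is \emph{young}. We distinguish three cases.

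\smallskip
\textbf{Case 1: low shocks.} Here $w_r\le-K-4\ln L_*$ and $z_r\le K$, so $\theta_r=e^{(w_r+z_r)/4}\le1/L_*$. Thus $|[\theta]|=\theta_r(e^\sigma-1)\le2N(\sigma)/L_*$. By (L1) these shocks contribute at most $2$ to $A(t)$.

\smallskip
\textbf{Case 2: young high shocks.} Let $S(t)$ be the sum, over the young 2-shocks in $\mathcal T$, of the lengths of the intervals $[\omega_r,\omega_l]\cap[-\lambda,\infty)$. Then $S(t_1)=0$. By \eqref{wjump}, a high shock contributes $2N(\sigma)$ to $S$. So the shocks of this case contribute at most $e^{K/2}S(t)$ to $A(t)$. Let us follow the changes of $S$.

Crossing a 1-front translates the interval $[\omega_r,\omega_l]$ downwards or leaves it fixed. At a time step, neither its lower endpoint nor its length increases. When two 2-fronts interact, the right state is unchanged and the reflected wave does not raise $w$ on the left. So the interval of an outgoing shock lies in the union of those of the incoming shocks, and these are young if the outgoing one is. Hence $S$ increases only when a 2-shock is created.

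Time steps add at most $C\tau L_*$ in this way, by (L2). Otherwise the new shock is reflected when a 1-shock of strength $\sigma$ meets a 1-rarefaction, and it adds to $S$ only if $w\ge-\lambda$ on its left. In that case a transmitted 1-shock of strength $\sigma'$ has $w\le K$ on its left and $w\ge-\lambda$ on its right. Therefore $2(\sinh\sigma'-\sigma')\le K+\lambda\le2\lambda$. By Lemma~\ref{int}(c), either $\sigma\le\sigma'+\eta$, or no shock is transmitted and $\sigma\le\eta$. So $\cosh\sigma\le C\lambda$, and the content of the new shock is at most $C\lambda d$. We conclude that $S\le CQ$ on $J$.

\smallskip
\textbf{Case 3: old high shocks.} Let $\mathcal F$ be the family of the 2-characteristics absorbed during $J$, in $\mathcal T$, on the right side of an old high shock. They have level at least $-\lambda$ throughout their life in $J$. Backwards in time each of them stays in $\mathcal T$, and it reaches either the line $t=t_1$ or a 2-rarefaction.

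Let $\mathcal R(t)$ be the set of the 2-rarefaction fronts at time $t$ whose right side emits a member of $\mathcal F$. The characteristics in $\mathcal F$ fill a finite union of polygons. By the divergence theorem, the contribution of this case to $\int_JA\,dt$ is at most
\begin{equation}\label{div}
\int_{I_3}\sqrt{u(y,t_1)}\,dy+2e^{K/2}\int_J\sum_{\alpha\in\mathcal R(t)}\eps_\alpha\,dt+o(1).
\end{equation}
The first term is at most $C$, because $|X|\le B$. It remains to prove that, for a.e.\ $t\in J$,
\begin{equation}\label{claim}
\sum_{\alpha\in\mathcal R(t)}\eps_\alpha\le CQ+O(\eta).
\end{equation}

Fix $\alpha\in\mathcal R(t)$. Let $\xi$ be the characteristic that it emits at time $t$, and let $t'$ be the time at which $\xi$ is absorbed by an old shock. This shock has an ancestor at time $t$, which is $\alpha$ or lies to the left of $\alpha$. Since 2-fronts do not cross, the line of successors of $\alpha$ must become a shock, or end, at some first time $t''\le t'$. Until then it lies between that line of ancestors and $\xi$, hence in $\mathcal T$.

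The whole size $\eps_\alpha$ is thus destroyed during $[t,t'']$, at time steps and in interactions with shocks. In all these interactions but the last, the shock has strength at most $\eta$. Call $\alpha$ \emph{exceptional} if the last one transmits a shock of content larger than $\lambda+1$.

If $\alpha$ is not exceptional, each of its interactions has $\cosh\sigma\le C\lambda$, and so destroys at most $C\lambda d$. Different fronts $\alpha$ take part in different interactions. Together with (L2), this bounds the total size of the non-exceptional fronts by $CQ$.

If $\alpha$ is exceptional, then just after $t''$ the transmitted shock has
\[
w_r\le K-2(\lambda+1)\le-\lambda-2,
\]
whereas $w\ge-\lambda$ on $\xi$. By \eqref{wjump}, 2-rarefactions of total size at least $1/2$ lie between this shock and $\xi$. They descend from fronts created after time $t$ in the strip bounded by $\xi$ and the successors of $\alpha$. For different $\alpha\in\mathcal R(t)$ these strips are disjoint, since $\xi$ cannot cross the next rarefaction front. By Lemma~\ref{scheme}(i) there are only $O(1)$ exceptional fronts, and their total size is $O(\eta)$. This proves \eqref{claim}.

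The three cases together give \eqref{sub}.
\end{proof}

\subsection{The pressure along particle paths}
We now show that shocks cannot survive the window without absorbing volume.

\begin{lemma}\label{press}
For large $\nu$,
\[
L(t_0+h;I)\le e^{C/h^2}\Big(e^{K/2}\int_{t_0}^{t_0+h}A\,dt+e^K\Big).
\]
\end{lemma}

\begin{proof}
Let $\psi(t)=\min\{t-t_0,\,t_0+h-t\}$ and
\[
W(y,t)=\int_{t_0}^t\psi(s)\rho(y,s)\,ds .
\]
The function $W$ is Lipschitz, and $0\le W\le e^K$ on $I_0$. A front that crosses the line through $y$ at time $s$ contributes $\psi(s)[\rho]/|\dot y|$ to $W_y$. Up to $O(\eta|\eps|)$, this equals $-\psi(s)$ times the jump of $v(y,\cdot)$ at $s$. The other jumps of $v(y,\cdot)$ are the increments $\DT\,\tilde F$. By Lemma~\ref{scheme}(ii) and (iii), $F(y,\cdot)$ has variation $O(1)$, and we obtain uniformly
\[
W_y=-\psi v+\int_{t_0}^t\psi'v\,ds+\int_{t_0}^t\psi F\,ds+o(1).
\]
Now $v=X_t+o(1)$ and $F=-Z_t+o(1)$, and $|X|+|Z|\le C$ on $I_0$ by \eqref{H} and \eqref{Z}. Integrating by parts, we find
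\begin{equation}\label{Wy}
|W_y+\psi v|\le C\qquad\text{on }I_0 .
\end{equation}

In particular $P=W(\cdot,t_0+h)$ has Lipschitz constant $C$. The Cauchy--Schwarz inequality gives $(\int\psi)^2\le P(y)\int\psi u\,ds$, where $\int\psi=h^2/4$. Since $\int_Iu\,dy\le C$, it follows that $\int_I dy/P\le C/h^2$. On the other hand, starting from a minimum point of $P$ in $I$,
\[
\int_I\frac{dy}P\ge\int_0^{1/4}\frac{ds}{\min_IP+Cs}=\frac1C\ln\Big(1+\frac C{4\min_IP}\Big).
\]
Hence
\begin{equation}\label{harnack}
W(y,t_0+h)\ge e^{-C/h^2}\qquad\text{for every }y\in I .
\end{equation}

Next we estimate the derivative of $W$ along a shock in $I_0$. Let the indices $-$ and $+$ denote its sides of lower and higher density, and put $k=K-2\ln\theta_+\ge0$. By \eqref{H}, $|v_+|\le k$ and $|v_-|\le k+2\sigma$. Thus $2\sinh\sigma=|[v]|\le2k+2\sigma$, so that $\sigma\le C(1+k)$ and
\[
\theta_+(1+|v_-|)\le Ce^{(K-k)/2}(1+k)\le Ce^{K/2}.
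\]
We compute $W_t+\dot yW_y$ on the side $-$. Using \eqref{Wy}, $|\dot y|\le2\theta_-\theta_+$ and $\theta_-N(\sigma)\le2\theta_-(e^\sigma-1)=2|[\theta]|$, we get
\begin{equation}\label{along}
N(\sigma)\,|W_t+\dot yW_y|\le CN(\sigma)\,\theta_-\theta_+(1+|v_-|)\le Ce^{K/2}|[\theta]| .
\end{equation}

Finally, let $Y(t)=L_f(t)$ with $f=\zeta_0W$. Then $Y(t_0)=0$, and $\|f\|\le Ce^K/h$ by \eqref{Wy}. Interactions do not increase $Y$, by Lemma~\ref{int}. Between interactions, $Y'\le Ce^{K/2}A$ by \eqref{along}. By \eqref{step}, a time step adds at most $C\DT(Y+e^K/h)$. Gronwall's lemma gives
\[
Y(t_0+h)\le Ce^{K/2}\int_{t_0}^{t_0+h}A\,dt+Ce^K/h ,
\]
and \eqref{harnack} concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}
Write $\mathcal L(t;I)=\ln(1+\limsup_\nu L(t;I))$. Lemmas~\ref{vol} and~\ref{press}, together with \eqref{Lstar}, give
\begin{equation}\label{rec}
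\mathcal L(t_0+h;I)\le\tfrac23\,\mathcal L(t_0;I_5)+C(K+h^{-2}).
\end{equation}
Let now $h$ and $T$ be as in the proposition, and let $q=9/10$. We apply \eqref{rec} on consecutive windows of lengths $h_k=h(1-q)q^k$, $k\ge0$, going backwards from $T$. These windows stay in $[T-h,T]$. The interval $I$ is enlarged by at most $5c\sum h_k=10e^Kh$, so it stays in $I_0$. After $j$ windows,
\[
\mathcal L(T;I)\le\big(\tfrac23\big)^j\sup_{t\le T}\mathcal L(t;\T)+C\sum_{k<j}\big(\tfrac23\big)^k\big(K+h^{-2}q^{-2k}\big).
\]
The supremum depends on the datum, but it is finite by Lemma~\ref{scheme}(i). Since $2/3<q^2$, letting $j\to\infty$ proves the proposition. \qed

\section{Regularization and flocking}\label{S5}

\subsection{Proof of Lemma~\ref{upper}}
Here $C=C(E,\|\phi\|_{BV})$. Let $\bar e(t)=\int e\,dy$. By Jensen's inequality and Lemma~\ref{scheme},
\[
\int\ln\rho\,dy\ge-o(1),\qquad-o(1)\le\bar e\le E+o(1),\qquad\int(v^2+|e|)\,dy\le C .
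\]
Between time steps, and up to errors $O(\eta)$, the measure $e_t+(\rho v)_y$ is nonpositive. Let $\mu(t)$ be the total rate of dissipation at time $t$, so that $\int\mu\,dt\le C$. The potential
\[
\Lambda(y,t)=X(y,t)-y+\int_0^y\big(e(y',t)-\bar e(t)\big)\,dy'
\]
is periodic, continuous in $y$, and bounded by a constant $C_0\le C$. At a time step it changes by at most $C\DT$. Between time steps and away from the fronts, with $q_0(t)=(\rho v)(0,t)$,
\[
\Lambda_y=u-1+e-\bar e+o(1),\qquad|\Lambda_t-v+\rho v-q_0|\le\mu+o(1).
\]

Fix $t_0\ge0$, put $s=t-t_0\in[0,1]$, and set $G_+=sw-\Lambda$ and $G_-=sz+\Lambda$. Away from the fronts,
\begin{align*}
(\partial_t\pm\rho\,\partial_y)G_\pm&\le\ln\rho-1-\rho\big(\tfrac12v^2\mp v+\ln\rho-\bar e-1\big)\mp q_0+\mu+o(1)\\
&\le C\mp q_0+\mu .
\end{align*}
Let $M_\pm(t)=\max_yG_\pm$, with one-sided limits included. We claim that $M_\pm'\le C\mp q_0+\mu$ almost everywhere.

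Consider $M_+$. If there are no fronts, any point can be moved along its characteristic. Otherwise $G_+$ is affine in $y$ between fronts, so the maximum is attained on one side of a front. For a.e.\ $t$, $M_+'$ is the derivative of $G_+$ along any such side. If this is a left side, then $\partial_yG_+\ge0$ and $\dot y\le\rho_l+O(\eta)$. If it is the right side of a 2-front, then $\partial_yG_+\le0$ and $\dot y\ge\rho_r-O(\eta)$. If it is the right side of a 1-front, then the left side is also a maximum point, by \eqref{wjump}. In every case $M_+'\le(\partial_t+\rho\,\partial_y)G_++o(1)$. The proof for $M_-$ is symmetric.

Interactions do not increase $M_\pm$. At a time step, since $v=(w-z)/2$, the value $G_+$ is replaced by at most
\[
(1-\kappa)G_++\kappa(G_--2\Lambda)+C\DT,\qquad\kappa=\tilde a\DT/2,
\]
and symmetrically for $G_-$. Both $w$ and $z$ have mean at least $-o(1)$, so $M_\pm\ge-C_0-1$. Hence $M=M_++M_-+2C_0+3$ is at least $1$, and a time step multiplies it by at most $1+C\DT$. The terms $\mp q_0$ cancel in the sum, so $M'\le C+2\mu$. As $M(t_0)\le C$, Gronwall's lemma gives $M\le C$ for $s\le1$. Thus $s\max\{w,z\}\le C$. Since $\max\{w,z\}=|v|+\ln\rho$, the lemma follows. \qed

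\subsection{Proof of Lemma~\ref{tail}}
Constants now depend on the quantities listed in the lemma. The data \eqref{approx} have $v_0^n$ and $\rho_0^n$ bounded from above in absolute value, and $\|X(\cdot,0)\|_{L^2}\le C$, uniformly in $n$. We first derive uniform bounds for the approximate solutions. Jensen's inequality gives
\[
\int_0^1\ln u\,dy\le\ln\int_0^1ue^{-|X|}dy+\|X\|_{L^1}\le C+\|X\|_{L^2}.
\]
So the energy inequality yields $\|v\|_{L^2}^2\le C(1+\|X\|_{L^2})$, while $\frac d{dt}\|X\|_{L^2}\le\|v\|_{L^2}+o(1)$. Moreover, the maximum of $|v|+\ln\rho$ does not increase at interactions, and a time step raises it by at most $\DT\|\tilde b\|_\infty$. Therefore, on $[0,T]$,
\begin{equation}\label{line}
\|v\|_{L^2}+\|X\|_{L^2}\le B,\qquad|v|+\ln\rho\le K,
\end{equation}
with $B$ and $K$ independent of $n$. These bounds pass to the exact solution, with which we work from now on.

Let $\Pi(y,t)=\int_0^t\rho(y,s)\,ds$, and use the index $0$ for initial values. By \eqref{lag} and \eqref{Z},
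\begin{equation}\label{Pi}
v=v_0+Z_0-Z-\Pi_y .
\end{equation}
Multiplying the momentum equation by $X$ and integrating over $(0,1)\times(0,t)$, we get
\[
n\,\Pi(0,t)=\int_0^t\!\!\int_0^1(1+v^2+XF)\,dy\,ds-\Big[\int_0^1Xv\,dy\Big]_0^t\le C .
\]
Since $X$ is increasing, $X\le2B$ on $[0,1/2]$. Define $V(y,t)=\int_0^y(2B+1-X)\,dy'$. For $1/n\le y\le1/2$ we have
\[
\int_0^y(1+|X|)\,dy'\le CV,\qquad\int_0^y|X_0|\,dy'\le Cy+C/n\le CV .
\]
Also $|Z-Z_0|\le C(1+|X|+|X_0|)$. Integrating \eqref{Pi} over $(0,y)$ gives $V_t\ge\Pi-CV$. Hence
\begin{equation}\label{V}
\max_{s\le t}V(y,s)+\int_0^t(t-s)\rho(y,s)\,ds\le CV(y,t).
\end{equation}

Suppose that $X(\delta,t)\ge-R$, with $1/n\le\delta\le1/16$. Since $\int_0^\delta|X|\,dy\le B\sqrt\delta$, we have $V(y,t)\le C(1+R)y$ for $\sqrt\delta\le y\le1/2$. By \eqref{V} and the monotonicity of $X$, it follows that $X(\sqrt\delta,s)\ge-C(1+R)$ for $s\le t$. Hence $\int_{\sqrt\delta}^{1/2}u(y,s)\,dy\le C(1+R)$. By \eqref{V} and the Cauchy--Schwarz inequality,
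\[
\frac{t^4}4\le C(1+R)\,y\int_0^t(t-s)u(y,s)\,ds .
\]
Dividing by $y$ and integrating over $(\sqrt\delta,1/2)$, we obtain $\ln\big(1/(2\sqrt\delta)\big)\le C(1+R)^2/t^2$. This fails for the value of $\delta$ in the statement. The right tail is symmetric. \qed

\subsection{Proof of Theorems~\ref{T1} and~\ref{T2}}
\emph{Uniform bounds on the circle.} Fix $t>0$. By Lemma~\ref{upper}, Proposition~\ref{key} applies at time $t$ with $I=\T$, $h=\frac12\min\{t,1\}$, $K=C/h$ and $B=B(E)$. Recall that $\tv\ln\rho\le\tv v\le4L$. In the limit $\nu\to\infty$ we have $\int u\,dy=1$ and $\int v\,dy=0$, so the variations control the supremum norms. The variation is the same in Eulerian and Lagrangian coordinates. Thus $(\rho^n,v^n)$ satisfies \eqref{main} for every $n$.

\smallskip
\emph{Uniform bounds on the line.} Given $R$, $T_1$ and $T$, let $\delta$ be the number in Lemma~\ref{tail} for $t=T_1$. For large $n$ and $T_1\le t\le T$, the interval $[-R,R]$ is occupied by particles in $[\delta,1-\delta]$. By \eqref{line} and monotonicity, $|X|\le2B/\sqrt\delta$ on $I_0=[\delta/4,1-\delta/4]$. Apply Proposition~\ref{key} with $I=[\delta/2,1-\delta/2]$ and $h=\min\{T_1,\delta e^{-K}/40\}$. Then \eqref{Lf}, with a cut-off supported in $I$, bounds $\sup|v|$ and $\tv v$ on $[\delta,1-\delta]$, and hence also $\tv\ln\rho$. As $\int_\delta^{1-\delta}u\,dy\le C$ and $\ln\rho\le K$, the function $\ln\rho$ is bounded there. So $(\rho^n,v^n)$ satisfies the estimate of Theorem~\ref{T2} for large $n$.

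\smallskip
\emph{The limit $n\to\infty$.} In both cases these bounds and the equations give Lipschitz continuity in time with values in $L^1_{loc}$, locally uniformly for $t>0$. The kinetic energies are bounded, and so are the second moments on the line. Hence $\rho^n$ and $m^n$ are tight. By Helly's theorem and a diagonal argument, a subsequence converges in $L^1$, locally uniformly for $t>0$. The limit $(\rho,m)$ satisfies the stated bounds. The source terms converge because $\phi$ is bounded, so \eqref{sys} and the entropy inequalities hold.

The fluxes and the source are bounded in $L^\infty(0,T;L^1)$, uniformly in $n$. Therefore $(\rho,m)(\cdot,t)$ converges weakly to the initial datum as $t\to0$. By Step 1 and lower semicontinuity, the energy at time $t$ does not exceed the initial one. Its two parts $\frac12\int\rho v^2$ and $\int\rho\ln\rho$ are weakly lower semicontinuous under our moment bounds, so each converges to its initial value. Strict convexity gives $\rho\to\rho_0$ in $L^1$. Then $\sqrt\rho\,v\to\sqrt{\rho_0}\,v_0$ in $L^2$, and $m\to\rho_0v_0$ in $L^1$. This proves Theorem~\ref{T2} and \eqref{main}.

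\smallskip
\emph{Flocking.} For $t\ge1$ the density lies between two positive constants, and we adapt the energy method of \cite{ACC2}. If $\int\phi>0$, then $\hat\phi(0)-\hat\phi(k)>0$ for each integer $k\ne0$. By the Riemann--Lebesgue lemma these numbers have a positive lower bound. Using the bounds on $\rho$, Parseval's identity and $\int\rho v\,dx=0$, we find $c_1>0$ such that
\[
-\int vF\,dy=\frac12\iint\phi(x-x')\rho\rho'(v-v')^2\,dx\,dx'\ge c_1\int v^2\,dy .
\]
So $\mathcal E=\int(\frac12v^2+u-1-\ln u)\,dy$ satisfies $\mathcal E'\le-c_1\|v\|_{L^2}^2$. This functional is comparable to $\|v\|_{L^2}^2+\|u-1\|_{L^2}^2$. Let $\chi$ be $X-y$ minus its mean, so that $\chi_t=v$ and $\chi_y=u-1$. Then
\[
\frac d{dt}\int v\chi\,dy=\|v\|_{L^2}^2-\int\frac{(u-1)^2}u\,dy+\int F\chi\,dy .
\]
Since $\|F\|_{L^2}\le C\|v\|_{L^2}$ and $\|\chi\|_{L^2}\le\|u-1\|_{L^2}$, the functional $\mathcal E+\epsilon\int v\chi\,dy$ is comparable to $\mathcal E$ and decays exponentially when $\epsilon>0$ is small. This gives \eqref{flock} for $p=2$. The other values of $p$ follow by interpolation with \eqref{main}. \qed

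\end{document}
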